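# The bilinear Hilbert transform along arbitrary polynomial curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the bilinear Hilbert transform along (P(t), Q(t)) for all real polynomials P, Q in the open Banach range, with a constant that depends only on the degrees and the exponents. Under a natural separation condition the uniform bound extends to $L^2\times L^2\to L^1$ and below $L^1$, including the endpoint $r=(d-1)/d$ left open by Li and Xiao. For every curve (t, Q(t)) we determine the range of boundedness exactly in terms of that of the classical bilinear Hilbert transform.

## 1. Introduction

For real polynomials $P,Q$ and Schwartz functions $f,g$ put
$$H_{P,Q}(f,g)(x)=\mathrm{p.v.}\int_{\mathbb R} f(x+P(t))\,g(x+Q(t))\,\frac{dt}{t},\qquad B_a=H_{t,\,at}.$$
Thus $B_a$ is the classical bilinear Hilbert transform. Constant terms only translate $f$ and $g$, so we assume $P(0)=Q(0)=0$. Throughout,
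$$1<p,q<\infty,\qquad 1/r=1/p+1/q,$$
and $\|T\|_{p,q}$ is the norm of $T:L^p\times L^q\to L^r$.

### Previous results

- X. Li [15] proved the $L^2\times L^2\to L^1$ bound for the curve $(t,t^d)$. Lie [17] extended it to non-flat curves.
- Li and Xiao [16] treated $(t,Q(t))$ for $Q$ of degree $d$ **without linear term**. Their bound is uniform in the coefficients and holds for $r>(d-1)/d$. They showed that it fails for $r<(d-1)/d$ and left the endpoint open.
- Dong [5] treated pairs $P,Q$ with distinct leading degrees and distinct trailing degrees.
- Gaitan and Lie [6] treated $(t,at+bt^\alpha)$ for $a\ne1$, $\alpha\ne1,2$ and $r>2/3$. They also state an extension to finite sums of powers **without quadratic term**.
- Lie [18] recently settled the resonant case $(t,at+bt^2)$, for $a\neq0,1$ and $r>2/3$. The constants in [6, 18] depend on $a$.

The optimal range for general polynomial curves is posed as an open problem, even in the bilinear case, by Guo, Li and Zhan [11, Question 1.4].

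### New results

**Theorem 1.** *If $r>1$, then $\|H_{P,Q}\|_{p,q}\le C(d,p,q)$ for all real polynomials $P,Q$ of degree at most $d$.*

The condition $r>1$ is necessary, because $H_{t,t}(f,g)$ is a multiple of the Hilbert transform of $fg$. To go further, $P$ must be kept away from $Q$. For $W=\sum w_kt^k$ write $[W]_\varrho=\sum|w_k|\varrho^k$. Call $(P,Q)$ *$\delta$-separated* if
$$[P-Q]_\varrho\ge\delta\max([P]_\varrho,[Q]_\varrho)\tag{1.1}$$
for all $\varrho>0$. For example, $(t,Q)$ is $\delta/2$-separated whenever $|Q'(0)-1|\ge\delta$ and $0<\delta\le1$, whatever the other coefficients are.

**Theorem 2.** *If $r\ge(d-1)/d$ and $r>2/3$, then $\|H_{P,Q}\|_{p,q}\le C(d,\delta,p,q)$ for all $\delta$-separated pairs of degree at most $d$. If no odd power of $t$ occurs in both $P$ and $Q$, the hypothesis $r>2/3$ can be dropped.*

The case $p=q=2$ extends the theorem of [15] to all separated pairs. The last sentence gives the endpoint in the theorem of [16].

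For a fixed pair, let $\nu$ be the largest order of a real zero of the rational function $1-Q'/P'$, with $\nu=0$ if there is none. Define a set $\mathcal S$ of at most two slopes as follows. It contains $\lim_{t\to0}Q/P$ if $P,Q$ vanish to the same odd order at $0$. It contains $\lim_{t\to\infty}Q/P$ if they have the same odd degree.

**Theorem 3.** *Let $P,Q$ be nonconstant, and suppose that $Q/P$ tends to $1$ neither at $0$ nor at $\infty$.*

*(a) If $r\ge\nu/(\nu+1)$, then $\|H_{P,Q}\|_{p,q}<\infty$ if and only if $\|B_a\|_{p,q}<\infty$ for all $a\in\mathcal S$.*

*(b) If $r<\nu/(\nu+1)$ and $t\mapsto(P(t),Q(t))$ is injective on $\mathbb R$, then $\|H_{P,Q}\|_{p,q}=\infty$.*

**Corollary 4.** *Let $Q$ be any real polynomial and $a=Q'(0)$. If $a=1$, then $\|H_{t,Q}\|_{p,q}<\infty$ if and only if $r>1$. If $a\ne1$, then*
$$\|H_{t,Q}\|_{p,q}<\infty\iff r\ge\frac{\nu}{\nu+1}\ \text{ and }\ \|B_a\|_{p,q}<\infty .$$

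The last condition always holds for $a=0$, and it holds for $r>2/3$ by Lacey and Thiele [12]. We prove nothing new about $B_a$ for $r\le2/3$, and we do not consider infinite exponents.

### Method

For a curve $(s,\gamma(s))$ set
$$L=\log\left|\frac{\gamma'}{1-\gamma'}\right|,\qquad\text{so that}\qquad L'=\frac{\gamma''}{\gamma'(1-\gamma')}.\tag{1.2}$$
Up to normalization, $L''$ is the Blaschke curvature of the web formed by $x$, $x+s$ and $x+\gamma(s)$.

Curves with $L''=0$ become lines in an exponential coordinate. Section 3 transfers the bounds for $B_a$ to such curves, with no new time-frequency analysis. Section 4 proves a smoothing inequality that takes effect as soon as frequency times curvature exceeds $1$. Section 5 shows that below this frequency a polynomial curve can be replaced by one with $L''=0$. Section 6 obtains the endpoint from a Carleson packing condition.

The exponential coordinate appears in Lie [18], where it is used for the maximal function and for one exceptional slope. Linearizing on small boxes and comparing local frequencies follows ideas of Christ [3], Christ–Durcik–Roos [4] and Gaitan–Lie [6]. The decomposition by dominant monomials is as in [2, 16]. The decomposition by the size of the Jacobian, and the example for Theorem 3(b), adapt [15, 16].

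## 2. Preliminaries

Fix an even smooth $\phi$ with $1_{[-1,1]}\le\phi\le1_{[-2,2]}$, and let $\psi(s)=\phi(s)-\phi(2s)$. The Hardy–Littlewood maximal operator is $M$. We sum series using the subadditivity of $\|\cdot\|_r^{\min(r,1)}$. A family of nonzero reals $\lambda_n$ is *lacunary* if each interval $[\lambda,2\lambda]$ contains $|\lambda_n|$ for boundedly many $n$.

We use the following known results. See [7] for (T1), (T2) and (T4).

**(T1)** $M$ is bounded on $L^p(\ell^2)$. If $\chi\in C_c^\infty(\mathbb R\setminus\{0\})$, $(\lambda_n)$ is lacunary and $\widehat{f_n}=\chi(\cdot/\lambda_n)\hat f$, then $\|f_n\|_{L^p(\ell^2)}\lesssim\|f\|_p$.

**(T2)** If finitely many Schwartz functions $F_n$ have Fourier support in $|\xi|\sim|\lambda_n|$, with $(\lambda_n)$ lacunary, then $\|\sum F_n\|_r\lesssim\|F_n\|_{L^r(\ell^2)}$ for $0<r<\infty$. See also [11, §2.1].

**(T3)** For any bilinear $T$,
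$$\Big\|\Big(\sum_{m,n}|T(f_m,g_n)|^2\Big)^{1/2}\Big\|_r\lesssim\|T\|_{p,q}\|f_m\|_{L^p(\ell^2)}\|g_n\|_{L^q(\ell^2)}.$$
This follows from Khintchine's inequality applied twice [9].

**(T4)** Bilinear Riesz–Thorin interpolation holds, also for target exponents below $1$.

**(T5)** $\sup_a\|B_a\|_{p,q}<\infty$ if $r>1$, and $\sup_{|a-1|\ge c}\|B_a\|_{p,q}<\infty$ if $r>2/3$ and $c>0$.

For (T5), Uraltsev and Warchalski [20, Theorem 1.1] give the uniform bound for $-1\le a<0$ and $r>2/3$. Permuting the three functions in the dual trilinear form gives the first assertion, the cases $a=0,1$ being classical. Li [14] proves the second assertion for $1<p,q<2$, and interpolation gives the rest. For the case $p=q=2$ of Theorem 2, the earlier results [8, 14] suffice. Theorem 3 does not use (T5).

**Lemma 5.** *Let $\ell_n>0$, let $I_n\subset[-C\ell_n,C\ell_n]$ be intervals, and let $\gamma_n\in C^1(I_n)$ satisfy $|\gamma_n|\le C\ell_n$ and $|1-\gamma_n'|\ge1/C$. Put*
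$$A_n(f,g)(x)=\ell_n^{-1}\int_{I_n}|f(x+s)g(x+\gamma_n(s))|\,ds.$$
*Then $\|A_n(f_n,g_n)\|_{L^r(\ell^2)}\lesssim\|f_n\|_{L^p(\ell^2)}\|g_n\|_{L^q(\ell^2)}$.*

*Proof.* We may assume that the family is finite and that $\ell_1\ge\ell_2\ge\cdots$ are powers of $2$. Let $F_n=A_n(f_n,g_n)$, and let $\mathbb E_n$ denote averaging over dyadic intervals of length $\ell_n$. The map $(x,s)\mapsto(x+s,x+\gamma_n(s))$ is injective, with Jacobian bounded below. Hence $\mathbb E_nF_n\lesssim Mf_n\,Mg_n$.

Let $r\le1$ and $G=\sum\mathbb E_nF_n$. We recall the proof of the inequality $\|\sum F_n\|_r\lesssim\|G\|_r$ from [1]. For $r=1$ it is an equality. For $r<1$, put $G_n=\sum_{m\le n}\mathbb E_mF_m$. Then
$$\int\sum_nF_n1_{\{G_n\le\lambda\}}=\int\sum_n(\mathbb E_nF_n)1_{\{G_n\le\lambda\}}\le\int\min(G,\lambda).$$
Thus $|\{\sum F_n>\lambda\}|\le|\{G>\lambda\}|+\lambda^{-1}\int\min(G,\lambda)$. Integrating against $\lambda^{r-1}d\lambda$ gives the inequality. Cauchy–Schwarz, Hölder and (T1) now prove the lemma for $r\le1$.

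Finally, $A_n(f,g)\lesssim\|g\|_\infty Mf$ gives the estimate for $q=\infty$. With $(f_n)$ fixed, interpolation between $q=p'$ and $q=\infty$ gives the case $r>1$. ∎

The next lemma is a variant of the uniform paraproduct estimate of [13].

**Lemma 6.** *Let $(\ell_j)$ and $(\sigma_j)$ be finite positive geometric sequences with ratios at least $2^{1/d}$. Let $m_j$ lie in a bounded set of Schwartz functions on $\mathbb R^2$, with $m_j(0,0)=0$. Then the bilinear multiplier $\Pi$ with symbol $\sum_jm_j(\ell_j\xi,\sigma_j\eta)$ satisfies $\|\Pi\|_{p,q}\lesssim1$.*

*Proof.* Let $K_j$ have symbol $m_j(\ell_j\xi,0)$, and put $K^*f=\sup_i|\sum_{j\le i}K_jf|+Mf$. The sum $\sum K_j$ is a Calderón–Zygmund operator with uniform constants, so $K^*$ is bounded on $L^p$ by Cotlar's inequality.

Suppose $\hat g$ is supported in $|\eta|\sim\mu$. After a smooth cutoff to $|z|\sim1$, the function
$$m_j(y,\sigma_j\mu z)-1_{\{\sigma_j\mu\le1\}}\,m_j(y,0)$$
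has Schwartz seminorms $O(\min(\sigma_j\mu,(\sigma_j\mu)^{-1}))$. Summing in $j$ gives
$$|\Pi(f,g)|\lesssim K^*f\cdot Mg.\tag{2.1}$$

Let $S_n$ and $\Delta_n$ have symbols $\phi(2^{-n}\xi)$ and $\psi(2^{-n}\xi)$. For $\hat f,\hat g\in C_c^\infty(\mathbb R\setminus\{0\})$,
$$\Pi(f,g)=\sum_n\Pi(S_{n-3}f,\Delta_ng)+\sum_n\Pi(\Delta_nf,S_{n-3}g)+\sum_{|m-n|\le2}\Pi(\Delta_mf,\Delta_ng).$$
The first sum is bounded by (T2), (2.1), the inequality $K^*S_{n-3}f\lesssim MK^*f$, and (T1). The second is symmetric to the first. For the third, $m_j(0,0)=0$ gives $\sum_j|K_j\Delta_mf|\lesssim M\Delta_mf$. So (2.1), Cauchy–Schwarz and (T1) apply. ∎

## 3. Curves of zero curvature

Put $e_b(x)=(e^{bx}-1)/b$, with $e_0(x)=x$. For $|a|\le3$ and $|bs|\le1/50$ define
$$\Gamma(s)=\Gamma_{a,b}(s)=e_b^{-1}(a\,e_b(s)).$$
Then $|\Gamma(s)|\le4|s|$, and
$$e_b(x+\Gamma(s))=(1-a)e_b(x)+a\,e_b(x+s),\qquad\Gamma'(s)=\frac{ae^{bs}}{1-a+ae^{bs}}.\tag{3.1}$$
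For $|b|\ell\le1/100$ let
$$F_\ell(f,g)(x)=\mathrm{p.v.}\int f(x+s)\,g(x+\Gamma(s))\,\phi(s/\ell)\,\frac{ds}s.$$

**Lemma 7.** *For any finite family of scales with $|b|\ell_n\le1/100$,*
$$\|F_{\ell_n}(f_n,g_n)\|_{L^r(\ell^2)}\le C(p,q)\,\|B_a\|_{p,q}\,\|f_n\|_{L^p(\ell^2)}\|g_n\|_{L^q(\ell^2)}.$$

*Proof.* Since $\Gamma_{a,b}(\ell s)=\ell\,\Gamma_{a,b\ell}(s)$, we may rescale so that $\max\ell_n=1$ and $|b|\le1/100$. The operators commute with translations, and use only values of the inputs within distance $8$ of $x$. So it suffices to estimate the norm over $[0,1]$ for smooth inputs supported in $[-10,10]$. Hölder's inequality then sums over unit intervals.

On $[-10,10]$ we have $e_b'\sim1$. Write $\tilde f=f\circ e_b^{-1}$, extended by zero. Put $X=e_b(x)$, $y=x+s$ and $Y=e_b(y)$. By (3.1),
$$F_{\ell_n}(f,g)(x)=\mathrm{p.v.}\int\tilde f(Y)\,\tilde g(X+a(Y-X))\,\omega_n(y-x)\,\frac{dY}{Y-X},\qquad\omega_n(s)=\phi(s/\ell_n)\frac{e_{-b}(s)}{s}.$$
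The functions $\omega_n(\ell_n\,\cdot)$ are uniformly smooth and supported in $[-2,2]$. Hence, for $|s|\le4\ell_n$,
$$\omega_n(s)=\sum_{k\in\mathbb Z}c_{n,k}\,e^{iks/(2\ell_n)},\qquad|c_{n,k}|\lesssim(1+|k|)^{-10}.$$

Choose $0\le\theta\in C_c^\infty(-1,1)$ with $\sum_{m\in\mathbb Z}\theta(\cdot-m)=1$, and set
$$f_{n,m,k}(y)=e^{iky/(2\ell_n)}\,\theta(y/\ell_n-m)\,f_n(y).$$
The function $F_{\ell_n}(f_{n,m,0},g_n)(x)$ vanishes unless $|x/\ell_n-m|\le3$. For such $x$, only $|y-x|\le4\ell_n$ occurs in the integral, so we may insert the Fourier series. At most seven values of $m$ contribute at each $x$. Therefore
$$|F_{\ell_n}(f_n,g_n)(x)|\lesssim\sum_k(1+|k|)^{-10}\Big(\sum_m\big|B_a(\tilde f_{n,m,k},\tilde g_n)(e_b(x))\big|^2\Big)^{1/2}.$$
Apply (T3) for each $k$, using $\sum_m|f_{n,m,k}|^2\le|f_n|^2$. The sum over $k$ converges because $r>1/2$. ∎

## 4. A smoothing inequality for small curvature

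Let $I$ be one of the intervals $\pm[1/4,4]$, let $\gamma\in C^3(I)$, and put
$$T(f,g)(x)=\int_If(x+s)\,g(x+\gamma(s))\,\psi(s)\,\frac{ds}{|s|}.$$

**Proposition 8.** *Let $0<\alpha,\kappa\lesssim1$. Suppose that on $I$, with $L$ as in (1.2),*
$$|\gamma|\lesssim1,\quad|\gamma'|\sim\alpha,\quad|1-\gamma'|\gtrsim1,\quad|L'|\lesssim1,\quad|L''|\sim\kappa.\tag{4.1}$$
*Let $\hat f$ be supported in $|\xi|\sim\lambda$ and $\hat g$ in $|\eta|\lesssim\lambda/\alpha$. If $N=\lambda\kappa\ge1$, then*
$$\|T(f,g)\|_1\lesssim N^{-1/30}\|f\|_2\|g\|_2 .$$
*The constant depends only on the implicit constants in the hypotheses, and not on $\alpha$ or $\kappa$.*

*Proof.* **Step 1: reduction.** It suffices to prove, for bounded functions with Fourier supports as above, that
$$\|T(f,g)\|_{L^1[0,1]}\lesssim N^{-1/15}\|f\|_\infty\|g\|_\infty.\tag{4.2}$$
To see this, let $U,V$ be smooth Fourier cutoffs that equal $1$ on the two supports and are supported in sets of the same form. The substitution $(x,s)\mapsto(x+s,x+\gamma(s))$ and the inequalities $\lambda,\lambda/\alpha\gtrsim1$ give, for arbitrary $f,g$,
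$$\|T(Uf,Vg)\|_{L^1[0,1]}\lesssim\|f\|_{L^1(w)}\|g\|_{L^1(w)},\qquad w=(1+|x|)^{-2}dx.$$
Interpolation with (4.2) gives the bound $N^{-1/30}\|f\|_{L^2(w)}\|g\|_{L^2(w)}$. Summing over integer translates by Cauchy–Schwarz proves the proposition.

To prove (4.2), we may assume that $N$ is large and $\|f\|_\infty=\|g\|_\infty=1$. The Fourier supports imply
$$\|g'\|_\infty\lesssim\lambda/\alpha,\qquad f=f_1'\ \text{ with }\ \|f_1\|_\infty\lesssim1/\lambda.$$
Let $|h|\le1_{[0,1]}$ and $\mathcal T=\int h\,T(f,g)$.

**Step 2: coordinates.** Let $b$ be any value of $L'$ on $I$. Then $|b|\lesssim1$ and $|L'-b|\lesssim\kappa$. Use $y,X,Y$ and tildes as in Section 3, and put $\Phi(X,Y)=e_b(x+\gamma(y-x))$. Then
$$\mathcal T=\iint\tilde h(X)\tilde f(Y)\tilde g(\Phi(X,Y))\,W(X,Y)\,dX\,dY,\qquad W=\phi(x)\,1_I(s)\frac{\psi(s)}{|s|}\,e^{-b(x+y)}.$$
The weight $W$ has bounded $C^1$ norm. It is supported in the set $\Omega$ where $|x|\le2$, $s\in I$ and $1/2\le|s|\le2$.

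Direct computation gives
$$\Phi_X=e^{b\gamma}(1-\gamma'),\qquad\Phi_Y=e^{b(\gamma-s)}\gamma',$$
which depend only on $s$, and
$$\partial_s\Phi_X=-e^{bs}\,\partial_s\Phi_Y=e^{b\gamma}\gamma'(1-\gamma')(b-L').$$
Hence all second derivatives of $\Phi$ are $O(\alpha\kappa)$ on a neighbourhood of $\Omega$ of fixed size.

**Step 3: linearization.** Let $\varepsilon=N^{-2/3}$, and fix $\vartheta\in C_c^\infty(-1,1)$ with integral $1$. Shift $(X,Y)$ by $(\alpha\varepsilon u,\varepsilon v)$ and average against $\vartheta(u)\vartheta(v)$. Taylor's formula gives
$$\Phi(X+\alpha\varepsilon u,Y+\varepsilon v)=\Phi+\varepsilon\Phi_Y\cdot(Ru+v)+O(\alpha\kappa\varepsilon^2),\qquad R=R(s)=\frac{\alpha\Phi_X}{\Phi_Y}.$$
Here $|R|\sim1$ and $\log|R|=\log\alpha+bs-L(s)$.

Dropping the Taylor remainder costs $O(N\varepsilon^2)=O(N^{-1/3})$, and undoing the shift in $W$ costs $O(\varepsilon)$. Thus
$$\mathcal T=\iint W\,\mathcal B\,dX\,dY+O(N^{-1/3}),\qquad\mathcal B=\iint h_X(u)f_Y(v)G(Ru+v)\,du\,dv,$$
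where
$$h_X(u)=\vartheta(u)\tilde h(X+\alpha\varepsilon u),\quad f_Y(v)=\vartheta(v)\tilde f(Y+\varepsilon v),\quad G(z)=\tilde g(\Phi+\varepsilon\Phi_Yz)1_{\{|z|\le C\}}.$$
Since $\|G\|_2\lesssim1$, Plancherel and Cauchy–Schwarz give
$$|\mathcal B|^2\lesssim\int|\widehat{h_X}(R\xi)|^2\,|\widehat{f_Y}(\xi)|^2\,d\xi.\tag{4.3}$$
We split this integral at $|\xi|=Z$, where $Z=N^{4/15}/\kappa$ is large.

**Step 4: low frequencies.** With $y(v)=e_b^{-1}(Y+\varepsilon v)$ we have
$$\tilde f(Y+\varepsilon v)=\varepsilon^{-1}e^{by(v)}\,\partial_v[f_1(y(v))].$$
Integration by parts gives $|\widehat{f_Y}(\xi)|\lesssim(1+|\xi|)/(\lambda\varepsilon)$. Since $\|h_X\|_2\lesssim1$, the part $|\xi|\le Z$ of (4.3) is $O((Z/(\lambda\varepsilon))^2)=O(N^{-2/15})$.

**Step 5: high frequencies.** For $n\in\mathbb Z$ put $w_n(x)=\sup_{|\zeta-n|\le1/2}|\widehat{h_X}(\zeta)|^2$. Sobolev's inequality on unit intervals gives
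$$\sum_nw_n(x)\lesssim\|\widehat{h_X}\|_2^2+\|(\widehat{h_X})'\|_2^2\lesssim1.$$
If $|\xi|>Z$ and $|R\xi-n|\le1/2$, then $n\ne0$ and $\log|R\xi/n|=O(1/Z)$. So the part $|\xi|>Z$ of (4.3) is at most a constant times
$$\sum_{n\ne0}w_n(x)\int_{|\xi|>Z}|\widehat{f_Y}(\xi)|^2\exp\big(-\tfrac12Z^2\log^2|R\xi/n|\big)\,d\xi .$$
Writing the Gaussian as a Fourier integral, this equals
$$\frac1{\sqrt{2\pi}}\int e^{-\tau^2/2}\,U_\tau(x)\,V_\tau(y)\,e^{iZ\tau\log|R(y-x)|}\,d\tau,$$
where
$$U_\tau(x)=\sum_{n\ne0}w_n(x)|n|^{-iZ\tau},\qquad V_\tau(y)=\int_{|\xi|>Z}|\widehat{f_Y}(\xi)|^2|\xi|^{iZ\tau}d\xi.$$
Both functions are $O(1)$ for $|x|\le2$ and $|y|\le4$.

Now $|(\log|R|)''|=|L''|\sim\kappa$. By van der Corput's lemma and Plancherel, convolution with $e^{iZ\tau\log|R|}$, restricted to any subinterval of $I$, has $L^2$ operator norm $O((Z\kappa|\tau|)^{-1/2})$. So the integral over $\Omega$ of the high-frequency part is $O((Z\kappa)^{-1/2})=O(N^{-2/15})$.

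Thus $\iint_\Omega|\mathcal B|^2\lesssim N^{-2/15}$, and (4.2) follows by Cauchy–Schwarz. ∎

## 5. Ranges of scales without zeros

In this section $P,Q$ have degree at most $d$, and none of $P,Q,P-Q$ vanishes identically. For $0<u<v<\infty$, let $H^{u,v}$ be $H_{P,Q}$ with the integral restricted to $u<|t|<v$. Define the rational function
$$\Theta=\frac{P'Q''-P''Q'}{P'Q'(P'-Q')},$$
which is symmetric in $P$ and $Q$. For a local branch $\gamma=Q\circ P^{-1}$ we have, at $s=P(t)$,
$$\gamma'=Q'/P',\qquad L'=\Theta,\qquad L''=\Theta'/P'.\tag{5.1}$$

Let $\mathcal Z$ be the set of nonzero complex zeros and poles of $P$, $Q$, $P-Q$ and $\Theta'$, omitting $\Theta'$ if it vanishes identically. It has $O_d(1)$ elements. Given a large $\Lambda$, call $[u,v]$ *clear* if no $z\in\mathcal Z$ satisfies $u/\Lambda<|z|<\Lambda v$.

Suppose $[u,v]$ is clear. Factoring any of these functions $W$ gives an integer $k_W$ and a real $c_W\ne0$ such that
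$$W(z)=c_Wz^{k_W}(1+O(\epsilon)),\qquad\frac{zW'(z)}{W(z)}=k_W+O(\epsilon),\qquad\epsilon(z)=\frac1\Lambda\Big(\frac u{|z|}+\frac{|z|}v\Big),\tag{5.2}$$
for complex $z$ with $u/4\le|z|\le4v$. For the three polynomials, $1\le k_W\le d$. Write $k=k_P$ and $l=k_Q$. Averaging (5.2) over a circle shows that $t^k$ occurs in $P$ and $t^l$ occurs in $Q$.

**Proposition 9.** *There is $\Lambda=\Lambda(d,\delta)$ with the following property. Suppose $[u,v]$ is clear and (1.1) holds for $u\le\varrho\le v$.*

1. *If $k\ne l$, or if $k=l$ is even, then $\|H^{u,v}\|_{p,q}\lesssim1$.*
2. *If $k=l$ is odd, then $\|H^{u,v}\|_{p,q}\lesssim1+\|B_a\|_{p,q}$ for some real $a$ with $|a-1|\gtrsim1$.*
3. *If every $z\in\mathcal Z$ has $|z|\ge\Lambda v$, then $k,l$ are the orders of $P,Q$ at $0$, and in (2) one can take $a=\lim_{t\to0}Q/P$. If every $z\in\mathcal Z$ has $|z|\le u/\Lambda$, then $k,l$ are the degrees, and one can take $a=\lim_{t\to\infty}Q/P$.*

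*The constants depend only on $d,\delta,p,q$.*

*Proof.* Constants in the terms $O(\epsilon)$ and $O(1/\Lambda)$ below do not depend on $\Lambda$.

### Step 1: reductions

After splitting $[u,v]$ in two, and exchanging $(P,f,p)$ with $(Q,g,q)$ if necessary, we may assume that $|c_Q|\varrho^l\le|c_P|\varrho^k$ on $[u,v]$. No splitting is needed if $k=l$. The exchange replaces $B_a$ by $\pm B_{1/a}$, which is harmless because we shall have $0<|a|\le2$.

We have $[W]_\varrho\sim\max_{|z|=\varrho}|W|$. So (1.1) and (5.2) give, for $u\le|t|\le v$,
$$|Q|\lesssim|P|,\qquad|P'-Q'|\sim|P'|\sim|P/t|.$$
Substituting $s=P(t)$ and applying Lemma 5 to a single function, we obtain
$$\Big\|\int_{\varrho\le|t|\le\min(2\varrho,v)}|f(x+P)g(x+Q)|\,\frac{dt}{|t|}\Big\|_r\lesssim\|f\|_p\|g\|_q\qquad(u\le\varrho\le v).\tag{5.3}$$

We may therefore discard any bounded number of dyadic scales. In particular, we may assume that $v/u$ exceeds any fixed constant. If $k\neq l$, we may also assume that $|c_Q|\varrho^l\le\Lambda^{-1}|c_P|\varrho^k$ on $[u,v]$. By (5.3), $H^{u,v}$ is bounded with some constant, so by density we may take $\hat f,\hat g\in C_c^\infty(\mathbb R\setminus\{0\})$.

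### Step 2: the curvature and the approximating curve

We work on the annulus $\mathbb A=\{u/2\le|z|\le2v\}$, where Cauchy's estimates allow us to differentiate (5.2). We shall find a power function $\kappa(\varrho)\lesssim1$, possibly identically zero, such that
$$|P\Theta|\lesssim1,\qquad|P^2\Theta'/P'|\sim\kappa(|z|)\quad\text{on }\mathbb A.\tag{5.4}$$
We then put $\tau(\varrho)=|c_Q|\varrho^l\kappa(\varrho)$.

*Case $k\ne l$.* Here $Q'/(P'-Q')=\text{const}\cdot z^{l-k}(1+O(1/\Lambda))$, and its logarithmic derivative is $P'\Theta$. Hence
$$P\Theta=\frac{l-k}k+O(1/\Lambda),\qquad\frac{P^2\Theta'}{P'}=\frac P{P'}(P\Theta)'-P\Theta=\frac{k-l}k+O(1/\Lambda).$$
So (5.4) holds with $\kappa\equiv1$.

*Case $k=l$.* Let $a_0=c_Q/c_P$. Then $0<|a_0|\le1$, and separation gives $|1-a_0|\ge\delta_1$ for some $\delta_1=\delta_1(d,\delta)\in(0,1]$. We can write
$$\frac{Q'}{P'-Q'}=\frac{a_0}{1-a_0}\,e^{\mathcal L},$$
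where $\mathcal L=O(\epsilon)$ is holomorphic, and real on the real axis. Since $\Theta=\mathcal L'/P'$, both quantities in (5.4) are $O(1/\Lambda)$. By (5.2), the estimate (5.4) holds with $\kappa$ a constant multiple of an integer power of $\varrho$. We take $\kappa\equiv0$ if $\Theta'\equiv0$.

For $G$ holomorphic on $\mathbb A$, let $\langle G\rangle$ be its mean over a circle centred at $0$. This mean does not depend on the radius, and
$$|G(z)-\langle G\rangle|\le\pi|z|\max_{|w|=|z|}|G'(w)|.\tag{5.5}$$
Define the real numbers $b=\langle\Theta\rangle$ and $\lambda_0=\langle\mathcal L\rangle$, and put $\mathcal D=\mathcal L-\lambda_0-bP$. Then $\lambda_0=O(1/\Lambda)$. Computing $b$ on $|z|=2v$ shows that $bP=O(1/\Lambda)$ on the whole disc $|z|\le2v$.

By (5.4) and (5.5), $|\Theta-b|\lesssim\kappa/|P|$. Since $\langle\mathcal D\rangle=0$ and $\mathcal D'=P'(\Theta-b)$, a second use of (5.5) gives
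$$|\mathcal D|\lesssim\kappa(|z|)\quad\text{on }\mathbb A.$$

Let $\Sigma(w)=a_0e^w/(1-a_0+a_0e^w)$, and define
$$a=\Sigma(\lambda_0),\qquad\Gamma=\Gamma_{a,b},\qquad E=Q-\Gamma\circ P.$$
Then $0<|a|\le2$ and $|a-1|\ge\delta_1/2$. The function $E$ is holomorphic on the disc $|z|\le2v$, and $E(0)=0$.

We have $Q'/P'=\Sigma(\mathcal L)$, and (3.1) gives $\Gamma'(P)=\Sigma(\lambda_0+bP)$. For small $w$, $\Sigma'(w)=a_0(1-a_0)(1+O(|w|))$. Hence
$$|E'|\sim|a_0P'\mathcal D|\lesssim\tau(|z|)/|z|\quad\text{on }\mathbb A.\tag{5.6}$$
Integrating $E'$ from $0$ and using the maximum principle, we obtain
$$|Q(t)-\Gamma(P(t))|\lesssim\tau(|t|)\qquad(u\le|t|\le v).\tag{5.7}$$

We also need $\tau$ to be increasing. Cauchy's estimates applied to $\Theta'=(\mathcal D'/P')'$ give $\kappa(u)\lesssim\max_{u/2\le|z|\le2u}|\mathcal D|$. By (5.6) and the maximum principle,
$$\tau(u)/u\lesssim\max_{|z|\le2u}|E'|\le\max_{|z|=v}|E'|\lesssim\tau(v)/v.$$
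Since $v/u$ is large and the exponent of $\tau$ is an integer, it follows that
$$\tau\equiv0\quad\text{or}\quad\tau(\varrho)=\text{const}\cdot\varrho^m\ \text{ with }m\ge1.\tag{5.8}$$
This also holds when $k\ne l$, with $m=l$.

In the first situation of assertion (3), the estimates (5.2) hold on the punctured disc with $\epsilon=|z|/(\Lambda v)$. Thus $c_Pt^k$ and $c_Qt^l$ are the lowest terms of $P$ and $Q$. If $k=l$, then $\mathcal L(z)\to0$ as $z\to0$, so $\lambda_0=0$ and $a=a_0$. The same argument applies at infinity. This identifies $k,l,a$ as claimed in (3).

### Step 3: dyadic pieces

Let $\ell_j=2^j$, and define $\varrho_j$ by $|c_P|\varrho_j^k=\ell_j$. Let $J=\{j\in\mathbb Z:8u\le\varrho_j\le v/8\}$, and put
$$\sigma_j=|c_Q|\varrho_j^l,\qquad\alpha_j=\sigma_j/\ell_j\le1,\qquad\kappa_j=\kappa(\varrho_j),\qquad\tau_j=\sigma_j\kappa_j.$$
For $j\in J$ define
$$T_j(f,g)(x)=\int_{u<|t|<v}f(x+P)\,g(x+Q)\,\psi(P/\ell_j)\,\frac{P'}{kP}\,dt.$$
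By (5.2), the kernels of $H^{u,v}$ and $\sum_{j\in J}T_j$ differ by $O(\epsilon(t)/|t|)$ for $32u\le|t|\le v/32$, and by $O(1/|t|)$ on the remaining scales. The function $\epsilon$ decays geometrically away from the two ends. So (5.3) bounds the difference, and it remains to estimate $\sum_{j\in J}T_j$.

Substitute $P(t)=\ell_js$ separately for $t>0$ and $t<0$. This gives
$$T_j(f,g)(x)=\frac1k\sum_\pm\pm\int_{I^\pm}f(x+\ell_js)\,g(x+\ell_j\gamma_j^\pm(s))\,\psi(s)\,\frac{ds}{|s|}.\tag{5.9}$$
Each $I^\pm$ is one of the intervals $[1/4,4]$ and $[-4,-1/4]$, and $I^-=(-1)^kI^+$.

The polynomials $P(\varrho_j\,\cdot)/\ell_j$ and $Q(\varrho_j\,\cdot)/\sigma_j$ have bounded coefficients. The derivative of the first is bounded away from zero on the relevant intervals. Hence $\gamma_j^\pm/\alpha_j$ has uniformly bounded derivatives of every order. By (5.1) and (5.4), $\gamma_j^\pm$ satisfies (4.1) with $\alpha=\alpha_j$ and $\kappa=\kappa_j$.

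### Step 4: removing the nonstationary part

Let $c=1/100$ if $k\neq l$, and $c=\delta_1/100$ if $k=l$. Put $\mathcal G=\{\pm(1+c)^n:n\in\mathbb Z\}$. Choose a smooth $\beta$ supported in $[(1+c)^{-1},1+c]$ with $\sum_{\mu\in\mathcal G}\beta(\eta/\mu)=1$ for $\eta\ne0$. Choose a smooth cutoff $\chi$ as follows.

- If $k\ne l$, then $C_1^{-1}\le|(\gamma_j^\pm)'|/\alpha_j\le C_1$ with $C_1=C_1(d)$. Take $\chi=1$ on $(2C_1)^{-1}\le|w|\le2C_1$, supported in $(4C_1)^{-1}\le|w|\le4C_1$. For large $\Lambda$ we have $4C_1\alpha_j\le1/2$.
- If $k=l$, then $\alpha_j=|a_0|$, and $|(\gamma_j^\pm)'/\alpha_j-\operatorname{sgn}a_0|\le c$ for large $\Lambda$. Take $\chi=1$ on $|w+\operatorname{sgn}a_0|\le4c$, supported in $|w+\operatorname{sgn}a_0|\le5c$.

Define
$$\widehat{f_{j,\mu}}(\xi)=\chi\Big(\frac{\xi}{\alpha_j\mu}\Big)\hat f(\xi),\qquad\widehat{g_\mu}(\eta)=\beta(\eta/\mu)\,\hat g(\eta).$$
On these supports, $|\xi|\le|\mu|/2$ in the first case, and $|\xi+\eta-(1-a_0)\mu|\le6c|\mu|$ in the second. In both cases,
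$$|\xi+\eta|\sim|\mu|.\tag{5.10}$$
So the translation-invariant bilinear operators below send $(f_{j,\mu},g_\mu)$ to a function with frequencies of size $|\mu|$.

Let $\mathcal I=\{(j,\mu)\in J\times\mathcal G:\sigma_j|\mu|\ge1\}$ and
$$S(f,g)=\sum_{(j,\mu)\in\mathcal I}T_j(f_{j,\mu},g_\mu).$$
The operator $\sum_JT_j-S$ has symbol $\sum_Jm_j(\ell_j\xi,\sigma_j\eta)$, where $m_j=n_j\cdot(1-\Xi_j)$ and
$$n_j(y,z)=\frac1k\sum_\pm\pm\int_{I^\pm}e^{i(ys+z\gamma_j^\pm(s)/\alpha_j)}\,\psi(s)\frac{ds}{|s|},\qquad\Xi_j(y,z)=\sum_{\omega\in\sigma_j\mathcal G,\ |\omega|\ge1}\chi(y/\omega)\,\beta(z/\omega).$$
We have $n_j(0,0)=0$, and $\Xi_j$ has uniformly bounded derivatives of every order.

By the choice of $\chi$, there is $c'>0$ such that $\Xi_j(y,z)=1$ whenever $|(y,z)|$ is large and $|y+z(\gamma_j^\pm)'(s)/\alpha_j|\le c'|(y,z)|$ for some $s$ and some sign. At all other large $(y,z)$, integration by parts shows that $n_j$ and its derivatives decay rapidly. So the $m_j$ lie in a bounded set of Schwartz functions, and Lemma 6 bounds $\sum_JT_j-S$.

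### Step 5: splitting the stationary part

For $n\in\mathbb Z$ let
$$\mathcal I_n=\{(j,\mu)\in\mathcal I:2^n\le\tau_j|\mu|<2^{n+1}\}.$$
If $k=l$, let $T_j^\flat$ be $T_j$ with $Q$ replaced by $\Gamma\circ P$. We decompose
$$S=\sum_{n\ge0}S_n^{\rm high}+\sum_{n<0}S_n^{\rm low}+S^\flat,$$
where, with every term evaluated at $(f_{j,\mu},g_\mu)$,
$$S_n^{\rm high}=\sum_{\mathcal I_n}T_j,\qquad S_n^{\rm low}=\sum_{\mathcal I_n}(T_j-T_j^\flat),\qquad S^\flat=\sum_{(j,\mu)\in\mathcal I,\ \tau_j|\mu|<1}T_j^\flat .$$
If $k\ne l$, then $\tau_j=\sigma_j$ and only the high terms occur. If $\tau\equiv0$, then $T_j=T_j^\flat$ by (5.7), and only $S^\flat$ occurs.

In $\mathcal I_n$, each $j$ is paired with boundedly many $\mu$, and
$$|\mu|\sim2^n/\tau_j,\qquad\alpha_j|\mu|\sim2^n\alpha_j/\tau_j.$$
Here $\tau_j/\alpha_j$ equals $\ell_j$ if $k\ne l$, and $\tau_j/|a_0|$ if $k=l$. By (5.8), the families $(\mu)$ and $(\alpha_j\mu)$ indexed by $\mathcal I_n$ are therefore lacunary, uniformly in $n$. So (T1) gives
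$$\|f_{j,\mu}\|_{L^p(\ell^2(\mathcal I_n))}\lesssim\|f\|_p,\qquad\|g_\mu\|_{L^q(\ell^2(\mathcal I_n))}\lesssim\|g\|_q.\tag{5.11}$$

### Step 6: the three estimates

*High terms.* By (5.10), (T2), Lemma 5 and (5.11), we have $\|S_n^{\rm high}\|_{p,q}\lesssim1$ for all $1<p,q<\infty$.

Now rescale (5.9) by $\ell_j$ and apply Proposition 8 with $\lambda=\sigma_j|\mu|$. Here $N=\tau_j|\mu|\ge2^n$, so
$$\|S_n^{\rm high}(f,g)\|_1\lesssim2^{-n/30}\sum_{\mathcal I_n}\|f_{j,\mu}\|_2\|g_\mu\|_2\lesssim2^{-n/30}\|f\|_2\|g\|_2.$$
Interpolation gives $\|S_n^{\rm high}\|_{p,q}\lesssim2^{-\theta n}$ for all $1<p,q<\infty$, with $\theta=\theta(p,q)>0$. This is summable over $n\ge0$.

*Low terms.* If $|w-w'|\lesssim1/|\mu|$, then $|g_\mu(w)-g_\mu(w')|\lesssim|\mu||w-w'|\,Mg_\mu(w)$. By (5.7), for $(j,\mu)\in\mathcal I_n$ with $n<0$,
$$|(T_j-T_j^\flat)(f_{j,\mu},g_\mu)(x)|\lesssim2^n\sum_\pm\int_{I^\pm}|f_{j,\mu}(x+\ell_js)|\,Mg_\mu(x+\ell_j\gamma_j^\pm(s))\,ds.$$
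So (5.10), (T2), Lemma 5, (T1) and (5.11) give $\|S_n^{\rm low}\|_{p,q}\lesssim2^n$. This is summable over $n<0$.

*The term $S^\flat$.* If $k$ is even, the two terms of (5.9) for $T_j^\flat$ cancel, so $S^\flat=0$.

Let $k$ be odd. The function $f_\mu=f_{j,\mu}$ does not depend on $j$. For each $\mu$, the indices $j\in J$ with $\tau_j|\mu|<1\le\sigma_j|\mu|$ form an interval $j_1\le j\le j_2$, possibly empty. When it is nonempty, the sum telescopes:
$$\sum_{j=j_1}^{j_2}T_j^\flat=\frac{\operatorname{sgn}c_P}k\big(F_{2^{j_2}}-F_{2^{j_1-1}}\big).$$
Also $|b|\ell_j=O(1/\Lambda)$ for $j\in J$, so Lemma 7 applies. By (5.10), (T2), Lemma 7 and (T1),
$$\|S^\flat(f,g)\|_r\lesssim\|B_a\|_{p,q}\|f_\mu\|_{L^p(\ell^2(\mathcal G))}\|g_\mu\|_{L^q(\ell^2(\mathcal G))}\lesssim\|B_a\|_{p,q}\|f\|_p\|g\|_q.$$
This completes the proof of Proposition 9. ∎

## 6. A single scale, including the endpoint

Put $D=Q-P$.

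**Lemma 10.** *Let $\nu\ge0$, $\nu/(\nu+1)\le r<1$ and $t_0\in\mathbb R$. For $i\ge0$ let $J_i$ be an interval, possibly empty, and let $h_i\le H_i$ be powers of $2$ with $h_{i+1}\le h_i/2$ and $H_i\lesssim2^{i\nu}h_i$. Suppose that on $J_i$*
$$|P-P(t_0)|\lesssim H_i,\qquad|D-D(t_0)|\lesssim h_i,\qquad|D'|\gtrsim2^ih_i.$$
*Then*
$$\Big\|\sum_i\int_{J_i}|f(x+P(t))\,g(x+Q(t))|\,dt\Big\|_r\lesssim\|f\|_p\|g\|_q.$$

*Proof.* After translating $f$ and $g$, we may assume $P(t_0)=Q(t_0)=0$. We may also assume $f,g\not\equiv0$. Let $A_i(x)$ be the $i$-th integral.

For a dyadic interval $K$ put $m_K=\inf_K(Mf\cdot Mg)$. For a dyadic interval $I$ of length $H_i$ put
$$\Sigma_{i,I}=\sum_{K\subset I,\ |K|=h_i}m_K.$$
The map $(x,t)\mapsto(y,z)=(x+P,x+Q)$ is injective on $I\times J_i$, with Jacobian $|D'|$. Its image lies in $\{y\in CI,\ |z-y|\le Ch_i\}$. Thus
$$\int_IA_i\lesssim2^{-i}h_i\sum_{I'}\Sigma_{i,I'},$$
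where $I'$ runs over boundedly many neighbours of $I$ of the same length. Hölder's inequality on each $I$ now gives
$$\int\Big(\sum_iA_i\Big)^r\le\sum_i\int A_i^r\lesssim\sum_i\sum_{|I|=H_i}H_i^{1-r}(2^{-i}h_i)^r\,\Sigma_{i,I}^r=\sum_Kc_K\,m_K^r.$$
Here, for $K\subset I$ with $|K|=h_i$ and $|I|=H_i$, we have set
$$c_K=H_i^{1-r}(2^{-i}h_i)^r\,w_K,\qquad w_K=(m_K/\Sigma_{i,I})^{1-r}.$$
For all other $K$ we set $c_K=0$.

We claim that $\sum_{K\subset U}c_K\lesssim|U|$ for every dyadic interval $U$. Fix $i$ with $h_i\le|U|$. For each $I$ of length $H_i$, the numbers $w_K^{1/(1-r)}$ with $K\subset I$ and $|K|=h_i$ sum to $1$. So Hölder's inequality gives
$$\sum_{K\subset U\cap I,\ |K|=h_i}w_K\le(|U\cap I|/h_i)^r.$$
If $H_i\le|U|$, the intervals of length $h_i$ therefore contribute at most $2^{-ir}|U|$. If $h_i\le|U|<H_i$, they contribute at most
$$2^{-ir}H_i^{1-r}|U|^r\lesssim2^{i(\nu(1-r)-r)}h_i^{1-r}|U|^r\le h_i^{1-r}|U|^r.$$
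Both bounds sum geometrically to $O(|U|)$, which proves the claim.

Apply the claim to the maximal dyadic intervals contained in $\{(Mf\,Mg)^r>\lambda\}$, and integrate in $\lambda$. This gives
$$\sum_Kc_Km_K^r\lesssim\int(Mf\,Mg)^r\lesssim\|f\|_p^r\|g\|_q^r.\qquad∎$$

**Lemma 11.** *The estimate*
$$\Big\|\frac1\varrho\int_{|t|\le\varrho}|f(x+P(t))\,g(x+Q(t))|\,dt\Big\|_r\le C\|f\|_p\|g\|_q$$
*holds in each of the following cases:*

*(a) $r\ge1$, with $C=2$;*

*(b) $(P,Q)$ is $\delta$-separated of degree at most $d$ and $r\ge(d-1)/d$, with $C=C(d,\delta,p,q)$;*

*(c) $P,Q,\nu$ are as in Theorem 3 and $r\ge\nu/(\nu+1)$, with $C=C(P,Q,\varrho,p,q)$.*

*Proof.* Part (a) follows from the inequalities of Minkowski and Hölder. So assume $r<1$.

(b) Rescale $t$ and $x$ so that $\varrho=1$ and $\max([P]_1,[Q]_1)=1$. Then $[D']_1\sim1$. Hence $|D'(t)|\sim\prod_z|t-z|$ on $[-1,1]$, where $z$ runs, with multiplicity, over the roots of $D'$ of modulus at most $2$.

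Let $Z_0$ consist of $0$ and the points of $[-1,1]$ nearest to these roots. Split $[-1,1]$ into $O_d(1)$ intervals, each having an endpoint $t_0\in Z_0$ that is a nearest point of $Z_0$ throughout the interval. On such an interval $|t-t_0|\le1$ and $|t-t_0|\le|t-z|$. It follows that $|t-z|\sim|t-t_0|+|z-t_0|$.

Let $J_i$ be the part of the interval where $2^{-i-1}<|t-t_0|\le2^{-i}$, and put
$$d_i=\prod_z(2^{-i}+|z-t_0|).$$
The sequence $d_i$ is nonincreasing, and $2^{-i(d-1)}\le d_i\le4^d$. On $J_i$ we have $|D'|\sim d_i$ and $|D-D(t_0)|\lesssim2^{-i}d_i$. So Lemma 10 applies with $\nu=d-1$, $H_i=4^d2^{-i}$ and $h_i=2^{-i+\lfloor\log_2d_i\rfloor}$.

(c) By compactness it suffices to work on one side of a small neighbourhood of a point $t_0$. Let $P-P(t_0)$ and $D-D(t_0)$ vanish at $t_0$ to orders $k$ and $n$. Then $n-k\le\nu$. Apply Lemma 10 to the dyadic shells around $t_0$, with $h_i=2^{-in}$ and $H_i=2^{-i\min(k,n)}$. ∎

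## 7. Proofs of the main results

Suppose first that one of $P,Q,P-Q$ vanishes identically. Then $H_{P,Q}(f,g)$ equals $f\,H_Qg$, $g\,H_Pf$ or $H_P(fg)$, where $H_Wf=\mathrm{p.v.}\int f(\cdot+W(t))\,dt/t$. The operator $H_W$ is bounded on $L^s$ for $1<s<\infty$, with a bound depending only on $s$ and $\deg W$ [19, Chapter XI, §2]. The third case does not occur for a nonzero separated pair.

So we may assume that none of the three polynomials vanishes identically. By Fatou's lemma, it suffices to bound $H^{u,v}$ uniformly in $0<u<v<\infty$.

**Proof of Theorem 2.** Remove from $[u,v]$ the intervals $(|z|/\Lambda,\Lambda|z|)$ for $z\in\mathcal Z$. Their contribution is bounded by Lemma 11(b). What remains consists of $O_d(1)$ clear intervals, to which Proposition 9 and (T5) apply. If no odd power occurs in both $P$ and $Q$, then case (2) of Proposition 9 never arises, and (T5) is not needed. ∎

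**Proof of Theorem 1.** Split $[u,v]$ into $O_d(1)$ intervals, on each of which a fixed one of $[P]_\varrho$, $[Q]_\varrho$, $[P-Q]_\varrho$ is the largest. Consider the trilinear form
$$\iint h(x)f(x+P(t))g(x+Q(t))\,\frac{dt}t\,dx$$
with $|t|$ restricted to one of these intervals. The substitutions $x\mapsto x-P(t)$ and $x\mapsto x-Q(t)$ permute the three functions. They replace $(P,Q)$ by $(-P,Q-P)$ and $(P-Q,-Q)$ respectively. One of these three pairs satisfies (1.1) on the interval with $\delta=1$.

Since $p,q,r'$ all lie in $(1,\infty)$, duality allows us to work with that pair and the permuted exponents. Now argue as for Theorem 2, using Lemma 11(a). ∎

**Proof of Theorem 3(a).** The ratio $[P-Q]_\varrho/\max([P]_\varrho,[Q]_\varrho)$ is continuous and positive, and by hypothesis it has positive limits at $0$ and $\infty$. So the pair is $\delta$-separated for some $\delta>0$.

Suppose $B_a$ is bounded for all $a\in\mathcal S$. Proposition 9, including assertion (3), handles all sufficiently small and all sufficiently large $|t|$. Lemma 11(c) handles the remaining compact range.

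Conversely, suppose $H_{P,Q}$ is bounded and $a\in\mathcal S$. Let $k$ be the corresponding odd order or degree, and put
$$(P_\varrho,Q_\varrho)(t)=\varrho^{-k}(P(\varrho t),Q(\varrho t)).$$
All these pairs give the same operator norm. As $\varrho\to0$ or $\varrho\to\infty$, whichever is appropriate, they converge coefficientwise to $(ct^k,act^k)$ with $c\ne0$.

Fix $x$ and $f,g\in C_c^\infty$. The principal values over $|t|\le R$ converge. The coefficient of $t^k$ in $P_\varrho$ is always $c$, so the elementary sublevel estimate for polynomials, applied on dyadic shells, gives
$$\int_{|t|>R,\ |P_\varrho(t)|\le C}\frac{dt}{|t|}\lesssim R^{-k/\deg P}$$
uniformly in $\varrho$. Hence $H_{P_\varrho,Q_\varrho}(f,g)\to\pm k^{-1}B_a(f,g)$ pointwise. By Fatou's lemma, $B_a$ is bounded. ∎

**Proof of Theorem 3(b).** Here $\nu\ge1$. Let $t_0$ be a real zero of $1-Q'/P'$ of order $\nu$. The hypothesis at $0$ implies $t_0\ne0$. If $P-P(t_0)$ vanishes to order $k$ at $t_0$, then $D-D(t_0)$ vanishes to order $k+\nu$.

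For small $\varepsilon>0$ and a large fixed $C$, put
$$h=C\varepsilon^{k+\nu},\qquad f(y)=\phi\Big(\frac{y-P(t_0)}h\Big),\qquad g(y)=\phi\Big(\frac{y-Q(t_0)}h\Big).$$
Consider $x=P(t_0)-P(t_1)$ with $\varepsilon\le t_1-t_0\le2\varepsilon$. These $x$ fill a set of measure $\sim\varepsilon^k$. For each of them, $f(x+P(t))g(x+Q(t))=1$ whenever $|t-t_1|\le\varepsilon^{\nu+1}$.

The map $(P,Q)$ is proper and injective, so every $t$ that contributes to the integral is close to $t_0$. There is thus no cancellation, and $|H_{P,Q}(f,g)(x)|\gtrsim\varepsilon^{\nu+1}$. Boundedness would imply
$$\varepsilon^{\nu+1+k/r}\lesssim\varepsilon^{(k+\nu)/r}\qquad(\varepsilon\to0),$$
which forces $r\ge\nu/(\nu+1)$. ∎

For $d\ge2$, the pair $P=t$, $Q=t+((1-t)^d-1)/d$ is $1$-separated and has $\nu=d-1$. So the condition $r\ge(d-1)/d$ in Theorem 2 is necessary.

**Proof of Corollary 4.** For $Q\equiv0$ the statement is classical. For $Q\not\equiv0$ and $a\ne1$ it follows from Theorem 3, since $B_0$ is always bounded. For $a=1$, Theorem 1 gives boundedness when $r>1$. Conversely, the scaling argument in the proof of Theorem 3(a) does not use separation. It shows that boundedness of $H_{t,Q}$ implies boundedness of $B_1$, which requires $r>1$. ∎
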